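\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\Ex}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Strong spatial mixing for list coloring\\ with a constant number of extra colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gamarnik, Katz and Misra proved strong spatial mixing for list colorings of triangle-free graphs when every vertex $v$, of degree $\Delta(v)$, has at least $\alpha\Delta(v)+\beta$ colors, with $\alpha>1.763\ldots$ and $\beta=\beta(\alpha)$. The conjectured coefficient is $\alpha=1$. We prove strong spatial mixing on triangle-free graphs with lists of size $\Delta(v)+\beta k(v)$, where $\beta$ is an absolute constant and $k(v)\ge1$ bounds the number of neighbors that $v$ shares with any other vertex. This gives the optimal coefficient $\alpha=1$ whenever codegrees are bounded. In particular, $\Delta+O(1)$ colors suffice on every graph of girth at least five, for every maximum degree $\Delta$. The proof replaces the recursion on marginals by a recursion on the local energies of a solution of the Poisson equation for the Glauber dynamics.
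\end{abstract}

\section{Introduction}

A uniformly random list coloring of a graph has strong spatial mixing if the influence of a set of vertices decays exponentially with distance, even when the colors of arbitrary other vertices are fixed. The question studied here is how long the lists must be for this to hold.

On the $\Delta$-regular tree, Jonasson \cite{Jon} showed that the Gibbs measure on $q$-colorings is unique for $q\ge\Delta+1$. For $q\le\Delta$ it is not. Strong spatial mixing on trees was obtained with about $1.763\Delta$ colors in \cite{GS}, with about $1.59\Delta$ colors in \cite{EGHSV}, and with $\Delta+3$ colors by Chen, Liu, Mani and Moitra \cite{CLMM}. A proof for $\Delta+1$ colors has been announced by D'Ambrosio, as reported in \cite{Trees}.

Less is known when the graph has short cycles. Goldberg, Martin and Paterson \cite{GMP} treated amenable triangle-free graphs at the ratio $\alpha^*=1.763\ldots$. Gamarnik, Katz and Misra \cite{GKM} treated all triangle-free graphs of bounded degree, with lists of size $\alpha\Delta(v)+\beta(\alpha)$ for $\alpha>\alpha^*$, and recorded the conjecture that $\alpha=1$ and $\beta=2$ suffice. Exponential decay of total influence is known on general graphs for $q\ge1.809\Delta$ and $\Delta\ge125$ \cite{CV,CFGZZ}. It is also known for $q\ge\Delta+3$ when the girth is large in terms of $\Delta$ \cite{CLMM,CFGZZ}.

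Mixing in time has recently advanced much further. Chen and Liu \cite{CL} proved rapid mixing of the Glauber dynamics with $(1+\delta)\Delta$ colors at girth five and large degree. The girth condition was removed in \cite{Boban}, and rapid mixing with $\Delta+2$ colors is announced in \cite{Glauber}. The usual passage from temporal to spatial mixing, however, needs balls of subexponential size. In a general graph, the number of boundary vertices can outgrow the decay that a spectral gap provides.

We prove strong spatial mixing with $\alpha=1$ on all triangle-free graphs of bounded codegree. The number of extra colors needed at a vertex is an absolute constant times its largest codegree. There is no condition on the growth of the graph, and the degrees may be small or very uneven. The coefficient $1$ is best possible, as the regular tree shows. We do not reach $\alpha=1$ for unrestricted codegrees. There, a shorter version of the argument replaces $\alpha^*$ by $4/3$.

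Several ideas in the proof come from earlier work. Bounding covariances through the gradient of a solution of the Poisson equation is the method of Helffer and Sj\"ostrand \cite{HS}. Our local identities are of Bochner type \cite{BCDP}, and Chen and Liu \cite{CL} used such identities on stars to bound the spectral gap for colorings. The contraction of an $\ell_2$ norm over colors, which rests on $Se^{-S}\le1/e$, is from the tree analysis of \cite{CLMM}. The main new step is Lemma \ref{lem:second}. It shows that the interactions between different neighbors of a vertex are small enough to be paid for by the extra colors.

Section \ref{sec:def} contains the definitions and the main result. Section \ref{sec:prelim} reduces it to a gradient estimate, which is proved in Section \ref{sec:proof}. Section \ref{sec:concl} describes what remains open.

\section{Definitions and Main Result}\label{sec:def}

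Let $G$ be a finite graph with vertex set $V$ and maximum degree at most $\Delta\ge1$. We write $N(v)$ for the set of neighbors of $v$, $\Delta(v)=|N(v)|$, $u\sim v$ for adjacency, and $d(\cdot,\cdot)$ for distance. Put
\[
k(v)=\max\Big\{1,\ \max_{w\ne v}|N(v)\cap N(w)|\Big\}.
\]
Each vertex has a list $L(v)\subseteq\{1,\dots,q\}$, where $q>\Delta$. A coloring $\sigma$, complete or partial, is valid if it respects the lists and gives adjacent vertices different colors. Let $\mu$ be the uniform measure on valid complete colorings, and let $\mu^C$ be $\mu$ conditioned on a valid partial coloring $C$. The $\ell_1$ distance between the marginals of two measures on $\Lambda\subseteq V$ is denoted by $\|\cdot\|_\Lambda$.

\begin{defin}
The pair $(G,L)$ has strong spatial mixing with constants $K,\gamma>0$ if, for all valid partial colorings $C_1,C_2$ and all $\Lambda\subseteq V$,
\[
\|\mu^{C_1}-\mu^{C_2}\|_\Lambda\le K|\Lambda|e^{-\gamma d(\Lambda,W)}.
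\]
Here $W$ is the set of vertices at which $C_1$ and $C_2$ differ, including those colored by only one of them.
\end{defin}

\begin{assumption}\label{assume}
The graph $G$ is triangle-free, and one of the following holds:
\begin{enumerate}
\item[(a)] $|L(v)|\ge\Delta(v)+\beta k(v)$ for every $v$;
\item[(b)] $|L(v)|\ge\frac43\Delta(v)+\beta$ for every $v$.
\end{enumerate}
\end{assumption}

\begin{thm}\label{thm:main}
There are absolute constants $\beta,\gamma_0>0$ such that every pair $(G,L)$ satisfying Assumption \ref{assume} has strong spatial mixing with $\gamma=\gamma_0/\Delta$ and with $K$ depending only on $q$.
\end{thm}

Case (a) is the main one. Since the constants do not depend on $|V|$, the theorem also holds for Gibbs measures on infinite graphs: condition on the colors outside a large finite region, and apply the theorem to that region together with its boundary. A graph of girth at least five has $k(v)=1$ for all $v$, so we obtain the following.

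\begin{cor}
Let $G$ be a finite or infinite graph of bounded degree and girth at least five. If $|L(v)|\ge\Delta(v)+\beta$ for every $v$, then strong spatial mixing holds and the Gibbs measure is unique. In particular, this is so for $q$-colorings with $q\ge\Delta+\beta$.
\end{cor}

\section{Preliminary technical results}\label{sec:prelim}

Norms and inner products of functions are taken in $L^2(\mu)$. Let $A_v$ be the set of colors of $L(v)$ that $\sigma$ does not use on $N(v)$. For $c\in A_v$, let $\sigma^{v\to c}$ be $\sigma$ with $v$ recolored $c$. Define
\[
E_vX(\sigma)=\frac1{|A_v|}\sum_{c\in A_v}X(\sigma^{v\to c}),\quad D_v=I-E_v,\quad
\cL=\sum_vD_v,\quad \cE(X)=\sum_v\|D_vX\|^2 .
\]
The operators $E_v$ and $D_v$ are orthogonal projections, and those belonging to nonadjacent vertices commute. If a prime denotes evaluation after resampling the color of $v$, then
\begin{equation}\label{eq:pair}
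\ip{X}{D_vY}=\tfrac12\Ex[(X-X')(Y-Y')].
\end{equation}
Since $|L(v)|\ge\Delta(v)+2$, any two valid colorings are connected by single-vertex recolorings. Hence $\cL f=\Phi$ has a solution whenever $\Ex\Phi=0$. The next theorem says that the solution depends only weakly on vertices far from those on which $\Phi$ depends. Its bound does not involve the size of $V_0$, which is why the growth of the graph plays no role.

\begin{thm}\label{thm:grad}
There are absolute constants $\beta,\gamma_0>0$ such that the following holds under Assumption \ref{assume}. Let $\cL f=\Phi$, where $\|D_v\Phi\|\le1$ for $v\in V_0$ and $D_v\Phi=0$ for $v\notin V_0$. Then
\[
\|D_vf\|\le K_1e^{-\gamma_0d(v,V_0)/\Delta}\qquad\text{for all }v\in V,
\]
where $K_1$ depends only on $q$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fixing the color of a vertex amounts to deleting the vertex and removing that color from the lists of its neighbors. This preserves Assumption \ref{assume} and does not decrease distances. We first remove in this way the part on which $C_1$ and $C_2$ agree. By the triangle inequality, it then suffices to compare $\mu$ with $\mu^C$, where $C$ is a valid coloring of a set $W'\subseteq W$. We may assume $d(\Lambda,W)\ge3$. Let $X$ be a function of the colors on $\Lambda$ with $|X|\le1$.

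For $J\subseteq W'$, let $\mu_J$ be $\mu$ conditioned to agree with $C$ on $J$. Let $J$ contain each vertex of $W'$ independently with probability $s$. Then
\begin{equation}\label{eq:interp}
\frac{d}{ds}\Ex_J\,\mu_J(X)=\Ex_J\sum_{w\in W'}\big(\mu_{J\cup\{w\}}(X)-\mu_{J\setminus\{w\}}(X)\big).
\end{equation}
Fix $J$. By greedy extension, the marginals of $\mu_{J\triangle\{w\}}$ and $\mu_J$ outside $N(w)\cup\{w\}$ have the same support. Each is proportional to a number of extensions to $N(w)\cup\{w\}$, which lies between $1$ and $q^{\Delta+1}$. Their ratio $\psi_w$ is therefore at most $q^{2\Delta+2}$, and it depends only on the colors at distance two from $w$. The sum in \eqref{eq:interp} equals $\mu_J(X\Phi)$, where
\[
\Phi=\sum_{w\in W'\setminus J}(\psi_w-1)-\sum_{w\in J}(\psi_w-1).
\]
Work in the list coloring instance on $G-J$ whose measure is $\mu_J$. There $\Ex\Phi=0$ and $\|D_v\Phi\|\le\Delta^2q^{2\Delta+2}$, and $D_v\Phi=0$ if $v$ is at distance more than two from $W$ in $G$. Solve $\cL f=\Phi$. Since $D_vX=0$ for $v\notin\Lambda$, Theorem \ref{thm:grad} gives
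\[
|\ip X\Phi|\le\sum_{v\in\Lambda}\|D_vf\|\le|\Lambda|\,\Delta^2q^{2\Delta+2}K_1e^{-\gamma_0(d(\Lambda,W)-2)/\Delta}.
\]
Integrating \eqref{eq:interp} over $s\in[0,1]$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:grad}}\label{sec:proof}

Throughout this section, $\beta$ is sufficiently large and $\theta=\sqrt\beta$. The constants hidden by $\lesssim$ and $O(\cdot)$ are absolute and do not depend on $\beta$. Put $k_v=k(v)$ in case (a) and $k_v=1$ in case (b). Define
\[
\ell_v=|L(v)|,\qquad \lambda_v=\frac1{|A_v|},\qquad
m_v=k_v+\sum_{u\sim v}\frac{k_u}{\ell_u},\qquad t_v=\frac{m_v}{\ell_v}.
\]
Only $\lambda_v$ is random. We have $k_v/\ell_v\le k_v\lambda_v\le1/\beta$ and $1/\ell_v\le t_v\le2/\beta$.

Because $G$ is triangle-free, conditioning on all colors outside $N(v)$, including that of $v$, fixes the sets $A_u$ for $u\sim v$. The colors $\sigma_u$, $u\sim v$, are then independent and uniform on these sets.

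\subsection*{Available colors}

Typically $\lambda_v$ is of order $1/\ell_v$, but it can be as large as $1/\beta$. The first two lemmas show that a function needs energy to concentrate on such exceptional colorings. Let $M_v$ be the expectation of $|A_v|-1$ given the colors outside $N(v)$.

\begin{lem}\label{lem:avail}
For every $v$,
\begin{equation}\label{eq:M}
M_v\ge(\ell_v-1)\exp\Big(-\frac{\Delta(v)+2\sum_{u\sim v}\lambda_u}{\ell_v-1}\Big)\ge\frac{\ell_v}3 .
\end{equation}
If $\omega\ge0$ does not depend on the colors on $N(v)$, then for every $X$,
\begin{align}
\Ex\Big[\frac{\omega M_vX^2}{|A_v|-1}\Big]&\le\big(1+O(\theta/\ell_v)\big)\Ex[\omega X^2]+O(1/\theta)\sum_{u\sim v}\Ex[\omega(D_uX)^2],\label{eq:sharp}\\
\Ex[\omega\lambda_vX^2]&\lesssim\frac1{\ell_v}\Big(\Ex[\omega X^2]+\sum_{u\sim v}\Ex[\omega(D_uX)^2]\Big).\label{eq:crude}
\end{align}
\end{lem}

\begin{proof}
Condition on the colors outside $N(v)$, so that we may take $\omega=1$. Write $\ell=\ell_v$ and $M=M_v$. A color $c\in L(v)\setminus\{\sigma_v\}$ lies in $A_v$ with probability $\prod_{u\sim v:\,c\in A_u}(1-\lambda_u)$. The product of these $\ell-1$ probabilities is at least $\prod_u(1-\lambda_u)^{1/\lambda_u}\ge\prod_ue^{-1-2\lambda_u}$. As in \cite{GKM}, the inequality of arithmetic and geometric means gives \eqref{eq:M}.

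Let $Y=|A_v|-1-M$ and $\cD(X)=\sum_{u\sim v}\|D_uX\|^2$. Recoloring one neighbor changes $Y$ by at most $1$. Hence $|D_uY|\le1$, and the Doob martingale gives $Y=\sum_{u\sim v}\xi_u$ with $|\xi_u|\le1$ and $E_u\xi_u=0$. Also $|Y|\le\ell$. We have
\begin{align*}
X^2-(E_uX)^2&=2XD_uX-(D_uX)^2,\\
X^2Y-(E_uX)^2E_uY&=\big(2XD_uX-(D_uX)^2\big)Y+(E_uX)^2D_uY .
\end{align*}
Multiply by $\xi_u$, take expectations and sum over $u$. This gives
\begin{equation}\label{eq:Y1}
|\Ex[X^2Y]|\le2\|X\|\sqrt{\ell\cD(X)}+\cD(X)
\end{equation}
and $\|XY\|^2\le2\|XY\|\sqrt{\ell\cD(X)}+\ell\cD(X)+\ell\|X\|^2$. The latter implies
\begin{equation}\label{eq:Y2}
\|XY\|^2\lesssim\ell\big(\|X\|^2+\cD(X)\big).
\end{equation}
Let $\chi=\min\{1,2|Y|/M\}$. By \eqref{eq:Y2}, $\|\chi X\|^2\lesssim(\|X\|^2+\cD(X))/\ell$. One recoloring changes $\chi$ by at most $2/M$, so \eqref{eq:pair} gives $\cD(\chi X)\lesssim\cD(X)+\|X\|^2/\ell$. Applying \eqref{eq:Y2} to $\chi X$, we get
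\begin{equation}\label{eq:Y3}
\|\chi XY\|^2\lesssim\|X\|^2+\ell\cD(X).
\end{equation}
Now $M+Y\ge\beta-1$, and $\chi=1$ when $M+Y<M/2$. Therefore
\[
\frac M{M+Y}=1-\frac YM+\frac{Y^2}{M(M+Y)}\le1-\frac YM+\frac{2Y^2}{M^2}+\frac{\chi^2Y^2}{M(\beta-1)} .
\]
Multiply by $X^2$, and use \eqref{eq:Y1}--\eqref{eq:Y3} together with $2\|X\|\sqrt{\cD(X)/\ell}\le\theta\|X\|^2/\ell+\cD(X)/\theta$. This proves \eqref{eq:sharp}. Finally, \eqref{eq:crude} follows from \eqref{eq:M} and \eqref{eq:sharp}.
\end{proof}

\begin{lem}\label{lem:double}
If $E_vX=0$, then
\[
\sum_{u\sim v}k_u\Ex[\lambda_u\lambda_vX^2]\lesssim t_v\cE(X)+\frac1\beta\sum_{w\ne v}\|D_wX\|^2\lesssim\frac{\cE(X)}\beta .
\]
\end{lem}

\begin{proof}
Note that $X=D_vX$, so $\|X\|^2\le\cE(X)$. In case (b), every vertex has $\lambda_u\le4/\ell_u$, and the claim is immediate. In case (a), apply \eqref{eq:crude} at $u$ with $\omega=\lambda_v$. The left side is then at most a constant times
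\[
\sum_{u\sim v}\frac{k_u}{\ell_u}\Big(\Ex[\lambda_vX^2]+\sum_{w\sim u,\ w\ne v}\Ex[\lambda_v(D_wX)^2]\Big).
\]
The first part is $O(t_v\cE(X))$ by \eqref{eq:crude} at $v$. In the second part each $w$ occurs at most $k_v$ times, while $k_v\lambda_v\le1$ and $k_u/\ell_u\le1/\beta$.
\end{proof}

\subsection*{Interaction between nearby vertices}

Let $T=\{v\}$ or $T=\{v,w\}$ be a set of neighbors of $u$, and let $g$ be a function that does not depend on the colors on $T$. Condition on the colors outside $T\cup\{u\}$, and mark conditional norms and inner products by a star. Let $B$ be the set of colors of $L(u)$ not used on $N(u)\setminus T$. Then $g$ is a function of $\sigma_u\in B$. Let $\Gamma$ be this function minus its average over $B$, extended by zero outside $B$.

Under this conditioning, $\lambda_u$ and the $\lambda_i$ with $i\in T$ each vary by a factor of at most $2$. In the estimates below they can therefore be moved into or out of a conditional norm.

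\begin{lem}\label{lem:local}
We have
\[
D_ug=\Gamma(\sigma_u)+r\ \text{ if }T=\{v\},\qquad
D_ug=\Gamma(\sigma_u)+\frac{\Gamma(\sigma_v)+\Gamma(\sigma_w)}{|B|-1}+r\ \text{ if }T=\{v,w\},
\]
where $\|r\|_*^2\lesssim\big(\lambda_u\prod_{i\in T}\lambda_i\big)\|D_ug\|_*^2$. In the first case $r=\Gamma(\sigma_v)/(|B|-1)$. Consequently, if $E_i\Psi=0$ for all $i\in T$, then
\[
|\ip\Psi{D_ug}_*|=|\ip\Psi r_*|\lesssim\Big(\lambda_u\prod_{i\in T}\lambda_i\Big)^{1/2}\|\Psi\|_*\|D_ug\|_* .
\]
\end{lem}

\begin{proof}
Two given colors of $B$ both lie in $A_u$ with conditional probability at least $1-4/\beta\ge1/2$. So \eqref{eq:pair} gives
\[
\|D_ug\|_*^2\ge\frac1{4|B|^2}\sum_{c,c'\in B}(\Gamma(c)-\Gamma(c'))^2=\frac1{2|B|}\sum_c\Gamma(c)^2 .
\]
Since $\Gamma$ sums to zero, $D_ug=\Gamma(\sigma_u)+|A_u|^{-1}\sum_{c\in B\setminus A_u}\Gamma(c)$. For $T=\{v\}$ this is the stated formula. For $T=\{v,w\}$ it gives
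\[
r=-\frac{\Gamma(\sigma_v)}{|B|-1}\ \text{ if }\sigma_v=\sigma_w,\qquad
r=\frac{\Gamma(\sigma_v)+\Gamma(\sigma_w)}{(|B|-1)(|B|-2)}\ \text{ if }\sigma_v,\sigma_w\in B\text{ are distinct},
\]
and $r=0$ otherwise. In both cases the sum of $r^2$ over all colorings of $T$ is $O(|B|^{-2}\sum_c\Gamma(c)^2)$. Each coloring of $T$ has conditional probability $O(\prod_{i\in T}\lambda_i)$, which gives the bound on $\|r\|_*$. Every term of $D_ug$ other than $r$ is independent of $\sigma_i$ for some $i\in T$, and so is orthogonal to $\Psi$.
\end{proof}

From now on let $\cL f=\Phi$, and put
\[
f_v=D_vf,\qquad a_v=\|f_v\|^2,\qquad b_v=\sum_{u\ne v}\|D_uf_v\|^2,\qquad x_v=a_v+b_v=\cE(f_v).
\]
The local energy $x_v$ is the quantity that will contract. Fix a vertex $p$ and let $U=N(p)$. Let $\hat x$ and $\phi$ be the maxima of $x_v$ and of $\|D_v\Phi\|$ over the vertices within distance two of $p$. Finally, set
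\[
h_v=\max\{\beta,\ |A_v|/m_v\},\qquad\text{so that}\qquad \beta\le h_v\le|A_v|/k_v\le q .
\]

\begin{lem}\label{lem:second}
In case (a),
\[
\sum_{v,w\in U,\ v\ne w}\Ex\big[\min\{h_v,h_w\}(D_vD_wf)^2\big]\lesssim\sum_{w\in U}(b_w+t_w\hat x)+q^3\phi^2 .
\]
\end{lem}

\begin{proof}
Fix distinct $v,w\in U$. They are not adjacent. Put
\[
F=D_vD_wf,\quad h=\min\{h_v,h_w\},\quad X=\sqrt h\,F,\quad\Psi=hF,\quad H=\cE(X).
\]
The weight $h$ depends on neither $\sigma_v$ nor $\sigma_w$. Thus $E_v$ and $E_w$ annihilate $X$ and $\Psi$, and $\|X\|^2\le H$. We bound $H$ by testing the equation $\cL f=\Phi$ against $\Psi$.

Resampling a vertex $u$ changes $h$ by a factor $1+O(\epsilon_u)$, where $\epsilon_u=\lambda_v\one_{u\sim v}+\lambda_w\one_{u\sim w}$. By \eqref{eq:crude},
\[
\sum_u\Ex[\epsilon_u^2X^2]\lesssim\beta^{-1}\Ex[(\ell_v\lambda_v+\ell_w\lambda_w)X^2]\lesssim H/\beta .
\]
With primes as in \eqref{eq:pair} and $\zeta=\sqrt{h'/h}$, we have
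\[
(\Psi-\Psi')(F-F')=(X-X')^2-\frac{(\zeta-1)^2}\zeta XX',\qquad F-F'=\frac{\zeta X-X'}{\sqrt{h'}} .
\]
Taking expectations and summing over $u$ yields
\begin{equation}\label{eq:cacc}
\ip\Psi{\cL F}\ge H/2,\qquad\cE(F)\lesssim H/\beta .
\end{equation}

Next, $f=F+E_vf_w+E_wf_v+E_vE_wf$. For any $g$, the product $\ip\Psi{D_uE_vg}$ vanishes unless $u\sim v$, and likewise for $w$. Hence
\[
\ip\Psi{\cL F}=\ip\Psi\Phi-\sum_{u\sim v}\ip\Psi{D_uE_vf_w}-\sum_{u\sim w}\ip\Psi{D_uE_wf_v}-\sum_{u\in N(v)\cap N(w)}\ip\Psi{D_uE_vE_wf}.
\]
The first term equals $\ip\Psi{D_v\Phi}\le\phi\sqrt{qH}$. To the others we apply Lemma \ref{lem:local}, using
\[
D_uE_vf_w=D_uf_w-D_uF,\qquad D_uE_vE_wf=f_u-D_uf_v-D_uf_w+D_uF .
\]
We obtain $H\lesssim\phi\sqrt{qH}+I_{vw}+I_{wv}+J$, where
\begin{align*}
I_{vw}&=\sum_{u\sim v}\big\|\sqrt{h\lambda_v\lambda_u}\,X\big\|\,\big(\|D_uf_w\|+\|D_uF\|\big),\\
J&=\sum_{u\in N(v)\cap N(w)}\big\|\sqrt{h\lambda_v\lambda_w}\,X\big\|\,\big\|\sqrt{\lambda_u}\,f_u\big\| .
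\end{align*}
Here $J$ comes from the term $f_u$ of $D_uE_vE_wf$. Its other three terms are covered by $I_{vw}+I_{wv}$, after discarding a factor $\lambda_w\le1$ or $\lambda_v\le1$.

Let $n_u=|N(u)\cap U|$. Then $n_p\le\ell_p$, and $n_u\le k_u$ for $u\ne p$. We claim that
\[
\sum_{u\sim v}n_u\Ex[h\lambda_v\lambda_uX^2]\lesssim H .
\]
For $u=p$, use $h\lambda_v\le1$ and \eqref{eq:crude}. For the remaining $u$, use $h\lambda_v\le1/m_v+\beta\lambda_v$. The first summand contributes $O(m_v^{-1}\sum_{u\sim v}k_uH/\ell_u)=O(H)$ by \eqref{eq:crude}. The second contributes $O(H)$ by Lemma \ref{lem:double}. This proves the claim. Since $n_u\ge1$ for $u\sim v$, Cauchy--Schwarz and \eqref{eq:cacc} now give
\[
I_{vw}^2\lesssim H\Big(\sum_{u\sim v}\frac{\|D_uf_w\|^2}{n_u}+\frac H\beta\Big).
\]
The sum $J$ has at most $k_v$ terms. By $h\lambda_v\le1/k_v$ and \eqref{eq:crude}, the square of the term indexed by $u$ is $O(H\hat x/(k_v\ell_w\ell_u))$. Combining these bounds and absorbing $H/\beta$ into the left side, we get
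\[
\Ex[hF^2]\le H\lesssim q\phi^2+\sum_{u\sim v}\frac{\|D_uf_w\|^2}{n_u}+\sum_{u\sim w}\frac{\|D_uf_v\|^2}{n_u}+\sum_{u\in N(v)\cap N(w)}\frac{\hat x}{\ell_w\ell_u}.
\]
Fix $w$ and sum over $v\in U\setminus\{w\}$. In the first and third sums each $u$ occurs at most $n_u$ times, and $u\neq w$ because $U$ is independent. So the first sum contributes at most $b_w$, and the third at most $\hat x\,\ell_w^{-1}\sum_{u\sim w}n_u/\ell_u\le t_w\hat x$. The second sum is symmetric to the first. There are at most $q^2$ pairs $(v,w)$, and the lemma follows.
\end{proof}

\subsection*{The contribution of one color}

Condition on the colors outside $U$, and fix a color $c$. Let
\[
U_c=\{v\in U:c\in A_v\},\qquad S=\sum_{v\in U_c}\lambda_v,
\]
and let $\Omega$ be the event that no vertex of $U$ has color $c$. Then $\mathbf P(\Omega)\le e^{-S}$. In the next lemma all norms and expectations refer to this conditional product measure.

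\begin{lem}\label{lem:color}
Let $z=\sum_{v\in U_c}\rho_vy_v$, where the $\rho_v$ are constants with $0\le\rho_v\le\lambda_v/(1-\lambda_v)$ and the function $y_v$ does not depend on $\sigma_v$.
\begin{enumerate}
\item[(a)] If constants $\tau_v$ satisfy $8\lambda_v\le\tau_v\le1$ for $v\in U$, then $\Ex[\one_\Omega z^2]\le Q_1/e+O(Q_2)$, where
\[
Q_1=\sum_{v\in U_c}\lambda_v(1+\tau_v)\|y_v\|^2,\qquad
Q_2=\sum_{v\in U_c}\sum_{w\in U\setminus\{v\}}\frac{\lambda_v\|D_wy_v\|^2}{\tau_v+\tau_w}.
\]
\item[(b)] $\Ex[\one_\Omega z^2]\le0.55\sum_{v\in U_c}\lambda_v\big(\|y_v\|^2+3\sum_{w\in U\setminus\{v\}}\|D_wy_v\|^2\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Every function $y$ of mean zero satisfies
\begin{equation}\label{eq:two}
|\Ex[\one_\Omega y]|\le\sum_{w\in U_c}\sqrt{\lambda_w}\,\|D_wy\|,\qquad S\,\Ex[\one_\Omega y^2]\le6\sum_{w\in U}\|D_wy\|^2 .
\end{equation}
Indeed, for a product measure, expanding in martingale differences gives $|\mathrm{Cov}(X,Y)|\le\sum_w\|D_wX\|\|D_wY\|$. The first bound follows, since $\|D_w\one_\Omega\|^2\le\lambda_w\one_{w\in U_c}$. For the second, write
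\[
y(\sigma)^2\le2y(\sigma^{w\to c})^2+2\big(y(\sigma)-y(\sigma^{w\to c})\big)^2,
\]
multiply by $\lambda_w\one_\Omega$, take expectations and sum over $w\in U_c$. The quantity $\lambda_w\Ex[\one_\Omega\, y(\sigma^{w\to c})^2]$ is at most the integral of $y^2$ over the event that $w$ is the only vertex of $U$ colored $c$. These events are disjoint, so the first terms contribute at most $2\|y\|^2\le2\sum_w\|D_wy\|^2$. By \eqref{eq:pair}, the second terms contribute at most $4\sum_w\|D_wy\|^2$.

Write $z=z_0+z_1$ with $z_0=\Ex z$, and let $S_\tau=\sum_{v\in U_c}\lambda_v\tau_v$. We have $(1-\lambda_v)^{-2}(1+\tau_v)^{-1}\le1-\tau_v/4$, so Cauchy--Schwarz gives
\[
z_0^2\le(S-S_\tau/4)\,Q_1 .
\]
Applying \eqref{eq:two} to $y_v-\Ex y_v$ and using $\rho_v\le2\lambda_v$, we get
\begin{align*}
\Ex[\one_\Omega z_1^2]&\le4S\sum_{v\in U_c}\lambda_v\Ex[\one_\Omega(y_v-\Ex y_v)^2]\lesssim Q_2,\\
|\Ex[\one_\Omega z_1]|&\le2\sum_{v,w\in U_c}\lambda_v\sqrt{\lambda_w}\,\|D_wy_v\|\le2\sqrt{2SS_\tau Q_2}.
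\end{align*}
If $S\le2$, expand the square and use $Se^{-S}\le1/e$:
\[
\Ex[\one_\Omega z^2]\le\Big(\frac1e-\frac{S_\tau}{4e^2}\Big)Q_1+O\big(\sqrt{S_\tau Q_1Q_2}\big)+O(Q_2)\le\frac{Q_1}e+O(Q_2).
\]
If $S>2$, then $e^{-S}z_0^2\le2e^{-2}Q_1$, and it is enough to use $z^2\le\frac e2z_0^2+O(z_1^2)$.

(b) Let $\cL_U=\sum_{w\in U}D_w$. For every $y$ we have $\Ex[\one_\Omega y^2]\le\nu\ip y{(I+3\cL_U)y}$, where $\nu$ is the operator norm of
\[
\one_\Omega(I+3\cL_U)^{-1}\one_\Omega=\int_0^1\one_\Omega\prod_{w\in U}\big(s^3I+(1-s^3)E_w\big)\one_\Omega\,ds .
\]
The integrand is a tensor product, of norm $\prod_{w\in U_c}(1-\lambda_w(1-s^3))\le e^{-S(1-s^3)}$. Therefore
\[
S\nu\le e^{-S}\sum_{j\ge1}\frac{S^j}{j!}\,\frac j{3j-2}\le\frac37+e^{-S}\Big(-\frac37+\frac{4S}7+\frac{S^2}{28}\Big)<0.547 .
\]
The maximum in the last step is attained at $S=\sqrt{77}-7$. Now use $z^2\le(1-1/\beta)^{-2}S\sum_v\lambda_vy_v^2$.
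\end{proof}

\subsection*{The contraction}

For a vector $y$ indexed by $V$, let $(Py)_v=\ell_v^{-1}\sum_{u\sim v}y_u$. This is the transition operator of a random walk that is killed at $v$ with probability $s_v=1-\Delta(v)/\ell_v$. The point of the next lemma is that, in case (a), the error is a small multiple of the killing probabilities.

\begin{lem}\label{lem:contract}
In case (a),
\begin{equation}\label{eq:conA}
x_p\le(Px)_p+O(1/\theta)\,\hat x\,(s+Ps+P^2s)_p+O\big(\phi\sqrt{\hat x}+q^3\phi^2\big).
\end{equation}
In case (b), the quantities $\tilde x_v=a_v+3b_v$ satisfy
\begin{equation}\label{eq:conB}
\tilde x_p\le0.99\max_{d(v,p)\le2}\tilde x_v+O(\phi^2).
\end{equation}
\end{lem}

\begin{proof}
Let $g=E_pf=f-f_p$. Then
\[
x_p=\ip{f_p}{\cL f_p}=\ip{f_p}{D_p\Phi}-\sum_{v\in U}\ip{f_p}{D_vg}.
\]
For $v\in U$, apply Lemma \ref{lem:local} at the vertex $v$ with $T=\{p\}$, and call the resulting objects $B_v,\Gamma_v,r_v$. Put $\rho_v=1/(|B_v|-1)\le\lambda_v/(1-\lambda_v)$. Then $\ip{f_p}{D_vg}=\Ex[f_p\,\rho_v\Gamma_v(\sigma_p)]$, and neither $\rho_v$ nor the function $\Gamma_v$ depends on $\sigma_p$.

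Given $\sigma$, choose $c$ uniformly from $A_p\setminus\{\sigma_p\}$, and let $f_p^c=f_p(\sigma^{p\to c})$. The coloring $\sigma^{p\to c}$ has law $\mu$, so $\ip{f_p}{D_vg}=\Ex[f_p^c\,\rho_v\Gamma_v(c)]$. Since $c\ne\sigma_p$, we have $c\in B_v$ exactly when $c\in A_v$. In that case
\[
\Gamma_v(c)=(D_vg-r_v)(\sigma^{v\to c})=(f_v-R_v)(\sigma^{v\to c}),\qquad R_v=D_vf_p+r_v .
\]

We first bound the contribution of the $R_v$. The weight $\lambda_p\rho_v$ does not depend on $\sigma_p$, so Cauchy--Schwarz gives
\begin{align*}
\big|\Ex[f_p^c\rho_v\one_{c\in A_v}R_v(\sigma^{v\to c})]\big|
&\le\Ex[\lambda_p\rho_vf_p^2]^{1/2}\,\Ex\big[\lambda_p^{-1}\rho_v\one_{c\in A_v}R_v(\sigma^{v\to c})^2\big]^{1/2}\\
&\lesssim\theta\,\Ex[\lambda_p\lambda_vf_p^2]+\|R_v\|^2/\theta .
\end{align*}
By Lemma \ref{lem:double}, $\sum_{v\in U}\Ex[\lambda_p\lambda_vf_p^2]\lesssim t_p\hat x+b_p/\beta$. By Lemma \ref{lem:local}, $\|R_v\|^2\lesssim\|D_vf_p\|^2+\Ex[\lambda_p\lambda_vf_v^2]$. Applying \eqref{eq:crude} at $p$ with $\omega=\lambda_v$, and then at $v$, gives $\Ex[\lambda_p\lambda_vf_v^2]\lesssim(\hat x/\ell_v+b_v)/\ell_p$. So the total contribution of the $R_v$ is $O(\eta)$, where
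\[
\eta=\theta t_p\hat x+\big(b_p+(Pb)_p\big)/\theta .
\]

What remains is $\Ex[f_p^cz_c]$, where $z_c=\sum_{v\in U_c}\rho_vf_v(\sigma^{v\to c})$. Hence, for every constant $\kappa>0$,
\begin{equation}\label{eq:split}
2x_p\le\Ex\Big[\frac{\kappa\ell_pf_p^2}{|A_p|-1}\Big]+\frac1{\kappa\ell_p}\Ex\sum_{c\in A_p\setminus\{\sigma_p\}}z_c^2+O(\eta)+2\phi\sqrt{\hat x}.
\end{equation}
To bound the second term, condition on the colors outside $U$. This fixes every $\rho_v$ and $h_v$ with $v\in U$. For $c\in L(p)\setminus\{\sigma_p\}$, the event $c\in A_p$ is the event $\Omega$ of Lemma \ref{lem:color}, and we apply that lemma with $y_v=f_v(\sigma^{v\to c})$. The resulting bounds are summed over $c$ by means of
\[
\sum_{c\in A_v}\lambda_vy_v^2=E_v(f_v^2),\qquad\sum_{c\in A_v}\lambda_v(D_wy_v)^2=E_v\big((D_wf_v)^2\big)\quad(w\in U\setminus\{v\}).
\]

\emph{Case (a).} Take $\kappa=1/e$. By \eqref{eq:M}, $\ell_p/e\le M_p+1+\sum_{v\in U}\lambda_v$. By Lemmas \ref{lem:avail} and \ref{lem:double}, the first term of \eqref{eq:split} is therefore at most $a_p+O(\eta)$.

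For the second term use Lemma \ref{lem:color}(a) with $\tau_v=\theta/h_v$. This is allowed because $\theta\lambda_v\le\tau_v\le1/\theta$. By \eqref{eq:crude}, $\Ex[\tau_vf_v^2]\le\theta m_v\Ex[\lambda_vf_v^2]\lesssim\theta t_v\hat x$. Also $1/(\tau_v+\tau_w)\le\min\{h_v,h_w\}/\theta$. With Lemma \ref{lem:second}, the second term is at most
\[
(Pa)_p+O\big(\theta\hat x(Pt)_p+(Pb)_p/\theta+q^3\phi^2\big).
\]
For large $\beta$, the total coefficients of $b_p$ and $(Pb)_p$ are at most $1$. Thus
\[
2x_p\le x_p+(Px)_p+O\big(\theta\hat x(t+Pt)_p+\phi\sqrt{\hat x}+q^3\phi^2\big).
\]
Assumption \ref{assume}(a) says that $k_v/\ell_v\le s_v/\beta$. Hence $t\le(s+Ps)/\beta$, and \eqref{eq:conA} follows.

\emph{Case (b).} Take $\kappa=0.629$. Since $e^{-3/4}>0.472$, \eqref{eq:M} gives $\kappa\ell_p\le\frac43M_p$ for large $\beta$. By \eqref{eq:sharp}, the first term of \eqref{eq:split} is at most $\frac43a_p+O(\eta)$. By Lemma \ref{lem:color}(b), the second is at most $\frac{0.55}{0.629}(P\tilde x)_p$, and the row sums of $P$ are at most $3/4$. Now $2x_p-\frac43a_p=\frac23\tilde x_p$ and $\eta\lesssim\hat x/\theta$. As $\frac32\cdot\frac34\cdot\frac{0.55}{0.629}<0.985$, we obtain \eqref{eq:conB}.
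\end{proof}

We can now finish the proof of Theorem \ref{thm:grad}. Let $x^*$ and $\phi^*$ be the maxima of $x_v$ and of $\|D_v\Phi\|$ over the ball of radius $500\Delta$ around $p$. We claim that
\begin{equation}\label{eq:final}
x_p\le x^*/4+K_0(\phi^*)^2,
\end{equation}
where $K_0$ depends only on $q$.

In case (a), inequality \eqref{eq:conA} holds at every vertex, and we iterate it $n=3(\Delta+1)$ times. The row sums of $P$ are at most $\Delta/(\Delta+1)$, so $P^n\one\le e^{-3}$. Since $s=\one-P\one$, we have $\sum_{j\ge0}P^js\le1$. Therefore
\[
x_p\le\big(e^{-3}+O(1/\theta)\big)x^*+O(n)\big(\phi^*\sqrt{x^*}+q^3(\phi^*)^2\big).
\]
This implies \eqref{eq:final} when the absolute constant $\beta$ is large enough. In case (b), iterate \eqref{eq:conB} $250$ times, and use $x_v\le\tilde x_v\le3x_v$ and $0.99^{250}<1/12$.

Applying \eqref{eq:final} at a vertex that maximizes $x_p$ shows that $x_v\le2K_0$ for all $v$. If $d(p,V_0)>500\Delta$, then $\phi^*=0$. By induction on $j$, we get $x_p\le2K_04^{-j}$ whenever $d(p,V_0)>500\Delta j$. Since $\|D_pf\|^2\le x_p$, Theorem \ref{thm:grad} holds with $\gamma_0=(\log2)/500$. \qed

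\section{Conclusion}\label{sec:concl}

On triangle-free graphs of bounded codegree, a bounded number of colors beyond the degree is enough for strong spatial mixing. For these graphs, which include all graphs of girth at least five, the conjecture recorded in \cite{GKM} holds up to the value of the additive constant.

Two parts of that conjecture are not settled here. First, our $\beta$ is a large constant, whereas the conjectured value is $2$. Second, when codegrees are comparable to degrees we obtain only $\alpha=4/3$. Case (a) gives $\alpha=1+\epsilon$ as long as $k(v)\le\epsilon\Delta(v)/\beta$. Beyond that range, the interactions estimated in Lemma \ref{lem:second} are no longer of lower order, and a proof for every $\alpha>1$ would have to treat them as part of the main term.

\end{document}
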